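# Ideal counts of plane curve singularities are uniform, including wild ramification and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the complete local ring of a reduced curve on a regular surface, with residue field $\mathbb F_q$. We prove that the number of ideals of $R$ of each colength is an integer polynomial in $q$ that depends only on the equisingularity type. There is no restriction on the characteristic, the ramification or the number of branches. This gives a finite algorithm for all Euler factors of zeta functions of monogenic orders. It answers a question of Kivinen and Tsai on wildly ramified orbital integrals for $GL_n$. It also shows that the weight polynomials of punctual Hilbert schemes of complex plane curve singularities are topological invariants, as the Oblomkov–Rasmussen–Shende conjecture predicts.

## 1. Introduction

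Let $(A,\mathfrak m)$ be a complete regular local ring of dimension two with residue field $k=\mathbb F_q$, such as $\mathbb Z_p[[\xi]]$ or $\mathbb F_q[[x,y]]$. A *curve* is a pair $(A,f)$ with $f\in\mathfrak m$ nonzero and squarefree. Put $R=A/(f)$ and
$$\zeta_R(t,v)=\sum_{I}t^{\operatorname{length}(R/I)}\,v^{\operatorname{gen}(I)} .$$
Here $I$ runs over the ideals of finite colength, and $\operatorname{gen}(I)$ is the minimal number of generators.

The infinitely near points of the curve form a rooted tree. The root $P_0$ is the closed point. The immediate successors of $P$ are the points where the strict transform of $f$ meets the exceptional curve $E_P$ of the blow-up at $P$. The *type* of the curve is this tree, up to isomorphism, together with:

- the degree $[k(P):k]$ of each point;
- the multiplicity of the strict transform of $f$ at each point;
- the proximity relation, which records the points lying on the strict transform of each $E_P$.

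A *framed curve* is a triple $C=(A,u,f)$ with $u\in\mathfrak m\setminus\mathfrak m^2$ and $u\nmid f$. Its *framed type* also records the points on the strict transform of $u=0$. By embedded resolution [Li, §9.2], both kinds of type are finite data. Neither refers to $q$ or to the characteristic.

### Results

**Theorem A.** *For every type $\mathcal T$ there is a rational function $\zeta_{\mathcal T}(Q,t,v)$, with expansion in $\mathbb Z[Q,v][[t]]$, such that*
$$\zeta_R(t,v)=\zeta_{\mathcal T}(q,t,v)$$
*coefficientwise, for every curve of type $\mathcal T$. A finite algorithm computes $\zeta_{\mathcal T}$ from $\mathcal T$.*

The completion of an order $\mathbb Z[\alpha]$ at any maximal ideal is such a ring $R$. So the theorem gives every Euler factor of its ideal zeta function, in every degree.

Now let $K$ be any nonarchimedean local field, with integers $\mathcal O$, uniformizer $\pi$ and residue field $\mathbb F_q$. Let $\gamma\in\mathfrak{gl}_n(\mathcal O)$ be regular semisimple and topologically nilpotent, with characteristic polynomial $f$. Its framed type is that of $(\mathcal O[[\xi]],\pi,f)$. Give volume 1 to $GL_n(\mathcal O)$ and to the maximal compact subgroup of the centralizer of $\gamma$.

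**Corollary B.**

1. *For each standard parahoric subgroup $\mathbf P$, the orbital integral of $\mathbf 1_{\operatorname{Lie}\mathbf P}/\operatorname{vol}(\mathbf P)$ at $\gamma$ is an integer polynomial in $q$, computable from the framed type.*
2. *For $\gamma$ near $0$, the Shalika germs are rational functions of $q$, computable from the framed type.*
3. *Every framed type occurs for tamely ramified elements in all large residue characteristics. Hence the tame formulas of [KT] also compute the wild case.*

**Corollary C.** *For a reduced complex plane curve singularity, consider the variety of ideals of a given colength with a given number of generators. Its Hodge–Deligne polynomial $E(x,y)$ lies in $\mathbb Z[xy]$ and depends only on the topological type of the singularity.*

### Previous results

Yun [Yu] proved rationality and a functional equation for zeta functions of orders, and related them to orbital integrals. Arthur [Ar] proposed using them in Beyond Endoscopy. They are known explicitly for quadratic orders; see [Es].

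Over $\mathbb C$, Maulik [Mau] proved that the Euler characteristics of the Hilbert schemes are given by the HOMFLY polynomial. Oblomkov, Rasmussen and Shende [ORS] conjectured that the weight polynomials are given by HOMFLY homology, and computed them for torus knots. Cherednik [Ch] made related conjectures over $\mathbb F_q$. For affine Springer fibers of torus links, see [BHM, KO].

The strongest general counting results I know concern orbital integrals, which are the leading coefficients of these series at $t=1$.

- Kivinen and Tsai [KT], building on Waldspurger, computed them for *tamely ramified* elements. They ask "whether a finite algorithm computes the Shalika germs of an arbitrarily ramified $\gamma$ in terms of a discrete set of invariants".
- Oblomkov [Ob] proved polynomiality and equisingular invariance without tameness, for *one rational branch in equal characteristic*. He also treats modules of higher rank, which we do not. He notes that his results do not determine the strata of fixed colength.

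Theorem A treats each colength separately, any number of branches, and mixed characteristic. I have not been able to consult the recent preprint [MP]. Its title concerns plane branches, so I claim no priority for a single branch over a field. I do not prove the comparison with HOMFLY homology.

### Method

Kedlaya [Ke] calls a mass *uniform* if one polynomial gives it for all local fields. He proves uniformity for $S_n$ and $(\mathbb Z/2)\wr S_n$ without classifying wild extensions. He encodes the objects by permutations and reduces to transitive ones by the Exponential Formula. He then evaluates the transitive terms as towers, whose inner sums are masses with $q$ replaced by a power of $q$.

Our proof has a similar shape, for the wreath product $\mathbb Z\wr S_n$. Section 3 attaches masses to its elements and finds universal linear relations among them. Section 4 uses a fact resembling the Exponential Formula: at $Q=1$, permutations form a free commutative algebra on cycles. This reduces the relations to a calculation with one cycle. Section 5 is the tower step.

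Reduction in Hecke algebras goes back to Deligne–Lusztig and He–Nie [HN], and is used in [KT, Ob]. To keep track of $t$ we add a vector, as in the mirabolic Hecke module [Tr]. To allow mixed characteristic we use only chains of $A$-modules, so no coefficient field is needed.

## 2. A refined statement

Let $C=(A,u,f)$ be a framed curve. The total ring of fractions $L$ of $R$ is a product of local fields, one for each branch. Let $\mathcal O_L$ be the normalization of $R$. Put
$$\delta=\operatorname{length}(\mathcal O_L/R),\qquad n=\operatorname{length}A/(u,f).$$
Lengths are taken over $A$. By Noether's formulas, the type determines $\delta$ and the framed type determines $n$.

A *lattice* is a finitely generated $R$-submodule $M\subset L$ with $ML=L$. Its degree is
$$\deg M=\operatorname{length}(M/M')-\operatorname{length}(\mathcal O_L/M')$$
for any lattice $M'\subset M\cap\mathcal O_L$. The module $M/uM$ has length $n$ over the discrete valuation ring $A/(u)$. Let $\lambda(M)\vdash n$ be the partition giving its isomorphism class. Define
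$$Z_\lambda(C;t)=\sum_{M\ni1,\ \lambda(M)=\lambda}t^{\deg M}\ \in\ t^{-\delta}\mathbb Z[[t]].$$

**Theorem 2.1.** *For each framed type $\mathcal T$ and each $\lambda$ there is a computable rational function $Z_{\mathcal T,\lambda}(Q,t)$, with expansion in $\mathbb Z[Q]((t))$, such that $Z_\lambda(C;t)=Z_{\mathcal T,\lambda}(q,t)$ for all $C$ of framed type $\mathcal T$.*

If $n=1$, then $R$ is a discrete valuation ring and $Z_{(1)}=1/(1-t)$. In Sections 3–5 we assume $n\ge2$.

We use Hall's theorem [Mac, II.4]. In a finite module over a discrete valuation ring, the number of submodules of given type and cotype is a universal integer polynomial in the size of the residue field.

## 3. Masses of affine permutations

Choose $w$ with $\mathfrak m=(u,w)$ and $w\nmid f$. Put $m=\operatorname{length}A/(w,f)$.

A *chain* is a decreasing sequence of lattices $F=(F_i)_{i\in\mathbb Z}$ with $F_i/F_{i+1}\cong k$ and $uF_i=F_{i+n}$. For $y\ne0$ put $\nu_F(y)=\max\{i:y\in F_i\}$. The relative position of two chains is the function
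$$\operatorname{pos}(F,G)(i)=\max\{\nu_G(y):\nu_F(y)=i\}.$$
Its value at $i$ is $j$ exactly when
$$F_i\cap G_j\ne (F_{i+1}\cap G_j)+(F_i\cap G_{j+1}).$$
This condition is symmetric. So $x=\operatorname{pos}(F,G)$ is a bijection of $\mathbb Z$, with inverse $\operatorname{pos}(G,F)$. Consequently
$$\nu_F(y)=i,\ \ \nu_G(y)=j\quad\Longrightarrow\quad j\le x(i)\ \text{ and }\ i\le x^{-1}(j), \tag{1}$$
$$F_i\subset G_j\quad\Longleftrightarrow\quad x(i')\ge j\ \text{ for all } i'\ge i. \tag{2}$$
We use the same definition of relative position for complete flags in a vector space.

Let $\mathcal W=\mathcal W_{n,m}$ be the finite set of bijections $x:\mathbb Z\to\mathbb Z$ with
$$x(i+n)=x(i)+n,\qquad x(i)>i,\qquad \sum_{i=0}^{n-1}\lfloor x(i)/n\rfloor=m .$$
The last sum is also the average of $x(i)-i$ over a period.

For a chain $F$, put $x_F=\operatorname{pos}(F,w^{-1}F)$. Then $x_F\in\mathcal W$. Indeed $wF_i\subset F_{i+1}$, and
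$$m=\operatorname{length}(w^{-1}F_0/F_0)=\#\{i<0:x_F(i)\ge0\}.$$
Define the *mass* of $x\in\mathcal W$ by
$$N(x)=\sum_{F:\ x_F=x,\ 1\in F_0}t^{\deg F_0}.$$

**Lemma 3.1.** *Each $Z_\lambda(C;t)$ is a linear combination of the $N(x)$. The coefficients are rational functions of $q$ depending only on $n,m,\lambda,x$.*

*Proof.* Let $\alpha\vdash n$ have partial sums $0=i_0<\dots<i_l=n$. By (2), the conditions $wF_{i_{h-1}}\subset F_{i_h}$ for $1\le h\le l$ say that $x_F$ lies in a fixed subset $\mathcal W_\alpha$.

Let $g_{\lambda\alpha}(q)$ count the filtrations of a module of type $\lambda$ with successive quotients $k^{\alpha_1},\dots,k^{\alpha_l}$. It is a polynomial by Hall's theorem. Refining each filtration to a chain gives
$$\sum_{x\in\mathcal W_\alpha}N(x)=\prod_h[\alpha_h]_q!\ \sum_\lambda g_{\lambda\alpha}(q)\,Z_\lambda(C;t).$$
The $h$-th step of such a filtration contains the image of $w^h$. Hence $g_{\lambda\alpha}=0$ unless the conjugate partition $\lambda'$ dominates $\alpha$, and $g_{\lambda\lambda'}=1$. The system is triangular and invertible. ∎

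Let $s_i$ exchange $i-1+jn$ and $i+jn$ for all $j$. Call $x\in\mathcal W$ *$i$-admissible* if $x(i-1)\ne i$. Equivalently, $x$ sends every integer into a strictly later orbit of $s_i$. So the $i$-admissible elements are stable under left and right multiplication by $s_i$.

Let $H$ be the free $\mathbb Z[Q,t^{\pm1}]$-module on $\mathcal W$. Extend $N$ linearly to $H$, with $Q\mapsto q$. For $i$-admissible $x$, define
$$x\Pi_i=Q^{\epsilon}(x+xs_i),\qquad \Pi_ix=Q^{\epsilon'}(x+s_ix).$$
Here $\epsilon=1$ if $x(i-1)>x(i)$, and $\epsilon=0$ otherwise. The exponent $\epsilon'$ is defined in the same way from $x^{-1}$. Also put $(\sigma x)(i)=x(i+1)-1$. Extend these operations linearly.

**Proposition 3.2.** *The mass $N$ vanishes on the following elements of $H$:*
$$x\Pi_i-\Pi_ix\qquad(1\le i\le n-1,\ x\ i\text{-admissible}),\tag{R1}$$
$$\Pi_0(x\Pi_0)-t^{-1}\sigma^{-1}(x\Pi_0)-Qt\,\sigma(x\Pi_0)\qquad(x\ 0\text{-admissible}).\tag{R2}$$

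*Proof.* An *$i$-panel* is the set of chains with prescribed $F_j$ for all $j\not\equiv i \pmod n$. Call it *full* if $\mathfrak mF_{i-1}\subset F_{i+1}$. A full panel has $q+1$ members, one for each line in the plane $F_{i-1}/F_{i+1}$.

Suppose $F,F'$ lie in one panel and $\operatorname{pos}(F,w^{-1}F')$ is $i$-admissible. Then $wF_{i-1}\subset F_{i+1}$ by (2), and $uF_{i-1}\subset F_{i+1}$ because $n\ge2$. So only full panels contribute to the sums below.

Fix a full panel and a chain $G$. The filtration induced by $G$ on the plane has two jumps $j<j'$, and so singles out a line. If $F_i/F_{i+1}$ is that line, then $\operatorname{pos}(F,G)$ takes the values $j,j'$ at $i-1,i$. For the other $q$ lines it takes the values $j',j$. Its values on the other residue classes do not depend on $F$.

Therefore, for any member $F''$ of the panel,
$$\#\{F:\operatorname{pos}(F,G)=x\}=\text{the coefficient of }\operatorname{pos}(F'',G)\text{ in }x\Pi_i .$$
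By symmetry,
$$\#\{F':\operatorname{pos}(G,w^{-1}F')=x\}=\text{the coefficient of }\operatorname{pos}(G,w^{-1}F'')\text{ in }\Pi_ix .$$
Here $F$ and $F'$ range over the panel, and $Q=q$.

For (R1), count pairs $(F,F')$ in a common $i$-panel with $\operatorname{pos}(F,w^{-1}F')=x$ and $1\in F_0=F'_0$. Give each pair the weight $t^{\deg F_0}$. Summing first over $F$ gives $N(x\Pi_i)$. Summing first over $F'$ gives $N(\Pi_ix)$.

For (R2), count triples $(F,F',F'')$ in a common $0$-panel with $\operatorname{pos}(F,w^{-1}F')=x$ and $1\in F''_0$. Use the same weight, which is constant on the panel. Summing over $F$ and then over $F'$ gives $N(\Pi_0(x\Pi_0))$.

On the other hand, the number of choices of $F''$ is $[1\in F'_{-1}]+q\,[1\in F'_1]$, where brackets denote indicators. Shifting the indices of a chain shows that
$$\sum_{F':\ x_{F'}=x',\ 1\in F'_j}t^{\deg F'_0}=t^jN(\sigma^jx').$$
So summing first over $F''$ and $F$ gives $t^{-1}N(\sigma^{-1}(x\Pi_0))+qt\,N(\sigma(x\Pi_0))$. ∎

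## 4. Reduction to cycles

Choose finitely many positive rationals $\mu=b/a$ in lowest terms. For each, choose an integer $d_\mu\ge1$ and a permutation $\eta_\mu\in S_{d_\mu}$, so that $\sum a d_\mu=n$ and $\sum b d_\mu=m$. Order the set
$$\{(r,\mu,c):\ r\in\tfrac1a\mathbb Z,\ 1\le c\le d_\mu\}$$
lexicographically. Identify it with $\mathbb Z$ as an ordered set, so that $r\ge0$ corresponds to $i\ge0$. Then $r\mapsto r+1$ corresponds to $i\mapsto i+n$. Define
$$x(r,\mu,c)=\begin{cases}(r+\mu,\ \mu,\ \eta_\mu(c))& r\in\mathbb Z,\\ (r+\mu,\ \mu,\ c)& r\notin\mathbb Z.\end{cases}$$
We call these elements of $\mathcal W$ *standard*.

**Proposition 4.1.** *The standard elements, together with (R1) and (R2), span $H\otimes\mathbb Q(Q,t)$.*

*Proof.* The rank of a matrix cannot increase under specialization. So it suffices to prove the statement at $Q=1$, over $\mathbb Q(t)$.

*Step 1: permutations are products of necklaces.* A *necklace* is a word in $X,Y$ containing both letters, taken up to rotation. Periodic words are allowed. Write $(U)$ for the necklace of a word $U$. Let $\mathcal S$ be the free commutative $\mathbb Q(t)$-algebra on necklaces, bigraded by the numbers of $X$'s and $Y$'s.

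Given $x\in\mathcal W$, attach the word $XY^{\lfloor x(i)/n\rfloor}$ to each $i\in\{0,\dots,n-1\}$. Concatenate these words along each cycle of $x$ modulo $n$. The product of the resulting necklaces is a monomial $[x]\in\mathcal S_{n,m}$. Equivalently, follow the trajectories of $x$ along the real line. Write $X$ at each stop, and $Y$ on crossing each *wall* $jn-\frac12$.

An element of $\mathcal W$ is thus a monomial whose $X$'s are labelled bijectively by $0,\dots,n-1$, with labels increasing along each run of consecutive $X$'s. The labellings of a fixed monomial are the linear extensions of a finite poset. Any two are connected by exchanging consecutive labels $i-1,i$ on incomparable elements.

Such an exchange replaces an $i$-admissible $x$ by $s_ixs_i$. At $Q=1$, the relations (R1) identify exactly these pairs. So the quotient by (R1) is $\mathcal S_{n,m}$.

*Step 2: the second relation.* Put $\rho=YX-tXY$, and extend the notation $(U)$ linearly. We claim that the images of (R2) span a space containing the part of bidegree $(n,m)$ of the ideal
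$$J=\big\langle\,(\rho U)(\rho V)+(\rho U\rho V)\ :\ U,V\text{ words, possibly empty}\,\big\rangle .$$
(These generators resemble the trace identities of a matrix of rank one, familiar from Calogero–Moser spaces.)

Let $g$ be a monomial such that $g\,(XYU)(YXV)$ has bidegree $(n,m)$. The displayed $X$ in $XY$ ends a run, and the displayed $X$ in $YX$ begins one. So there is a labelling giving them the labels $n-1$ and $0$. The resulting $x$ is $0$-admissible, because these labels lie in different cycles.

Put
$$\Omega(p,p')=g\,(pU)(p'V),\qquad \Omega'(p,p')=g\,(pVp'U).$$
Conjugation by $s_0$ moves the stops at $-1$ and $0$ to the opposite sides of the wall between them. The operations $\sigma$ and $\sigma^{-1}$ move the walls one step right and left. Hence
$$[x]=\Omega(XY,YX),\qquad[s_0xs_0]=\Omega(YX,XY),$$
$$[\sigma x]=\Omega(XY,XY),\qquad[\sigma^{-1}x]=\Omega(YX,YX).$$
Replacing $x$ by $xs_0$ exchanges the continuations of the two trajectories after these stops. So the same four formulas hold for $xs_0$, with $\Omega'$ in place of $\Omega$.

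At $Q=1$, relation (R2) is
$$x+xs_0+s_0x+s_0xs_0-t^{-1}\sigma^{-1}(x+xs_0)-t\,\sigma(x+xs_0).$$
Its image is $-t^{-1}\big(\Omega(\rho,\rho)+\Omega'(\rho,\rho)\big)$. This proves the claim.

*Step 3: a single cycle.* Fix a bidegree $(i,j)$ with $i,j\ge1$. Work modulo $J$ and modulo products of two or more necklaces. Then $(\rho U\rho V)\equiv0$, which says
$$(\rho\,U\,YX\,V)\equiv t\,(\rho\,U\,XY\,V).$$
Put $\theta=(\rho X^{i-1}Y^{j-1})$. For every word $U$ of bidegree $(i-1,j-1)$, sorting its letters gives $(\rho U)\equiv t^{e(U)}\theta$ for some $e(U)\ge0$. That is,
$$(YXU)\equiv t\,(XYU)+t^{e(U)}\theta. \tag{3}$$

Write any necklace of bidegree $(i,j)$ as $\kappa=(VX)$. Move the last $X$ to the front, one letter at a time. Passing an $X$ changes nothing, and passing each of the $j$ letters $Y$ is an application of (3). Since $(XV)=\kappa$, we obtain
$$(1-t^j)\,\kappa\equiv p_\kappa(t)\,\theta ,$$
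where $p_\kappa$ is a sum of $j$ powers of $t$. In particular $p_\kappa\ne0$.

So any two necklaces of the same bidegree are congruent to nonzero multiples of each other. By induction on degree, any choice of one necklace in each bidegree generates the algebra $\mathcal S/J$.

*Step 4: conclusion.* For standard $x$, a cycle of $\eta_\mu$ of length $h$ contributes to $[x]$ a necklace of bidegree $(ha,hb)$. Its successive pieces are $XY^{\lfloor r+\mu\rfloor-\lfloor r\rfloor}$, so it depends only on $h$ and $\mu$. This selects one necklace in each bidegree. Every monomial of bidegree $(n,m)$ in the selected necklaces comes from a standard element. By Step 3, these monomials span $(\mathcal S/J)_{n,m}$. ∎

## 5. The tower step

Call an infinitely near point of $C$ *good* if the reduced total transform of $uf=0$ consists there of two regular curves meeting transversally. Otherwise call it *bad*. By embedded resolution, the number $c(C)$ of bad points is finite. The root is bad because $n\ge2$.

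Call a point a *corner* if it lies on two components of the total transform of $u=0$. Corners in the tree are bad. An *exit* is a non-corner point $P\ne P_0$ of the tree such that all points strictly between $P_0$ and $P$ are corners. Each branch passes through exactly one exit.

An exit $P$ gives a framed curve $C_P=(A_P,u_P,f_P)$. Here $A_P$ is the completed local ring at $P$, $u_P$ defines the exceptional curve through $P$, and $f_P$ defines the strict transform. Write $R_P$, $L_P$, $n_P$ for its invariants, and put $e_P=[k(P):k]$. Then $L=\prod_PL_P$.

The tree of $C_P$ is the subtree starting at $P$. So the framed type of $C$ determines the exits, their degrees and their framed types. Moreover
$$c(C_P)<c(C). \tag{4}$$

Now assume $q>n$. The curve $f$ has at most $n$ tangent directions. So we can choose $w$ with $\mathfrak m=(u,w)$ such that $w=0$ is not tangent to $f$.

For $\mu=b/a$ in lowest terms, choose $i,j$ with $ia+jb=1$, and put
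$$z=w^a/u^b,\qquad \varpi=u^iw^j,\qquad B_\mu=A[\varpi,z^{\pm1}].$$

**Lemma 5.1.** *Each exit $P$ has a slope $\mu_P>0$, determined by the framed type, with the following properties. Put $L_\mu=\prod_{\mu_P=\mu}L_P$.*

1. *The image of $B_\mu$ in $L_\mu$ is $\prod_{\mu_P=\mu}R_P$.*
2. *One can take $u_P=\varpi$. Then $A_P/(\varpi)$ is the completion of $k[z]$ at a monic irreducible polynomial $g_P\neq z$ of degree $e_P$. Distinct exits of the same slope have distinct $g_P$.*

*Proof.* Consider $P_0$, or a corner reached from it through corners. By induction, its local ring has residue field $k$ and is a localization of $A[u',w']$. Here $u',w'$ are regular parameters forming a basis of the group of Laurent monomials in $u,w$. They define the two components of the total transform of $uw=0$ through the point.

Blow up this point. On the exceptional curve $E$, the pair $(a,b)=(\operatorname{ord}_Eu,\operatorname{ord}_Ew)$ is the sum of the pairs of those two components. This is the Stern–Brocot recursion, starting from $(1,0)$ and $(0,1)$. So the pairs are coprime, distinct for distinct $E$, and determined by the framed type. Give the exits on $E$ the slope $b/a$.

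These exits avoid the points $w'/u'=0,\infty$. For the first blow-up, this uses the choice of $w$. We have $w'/u'=z^{\pm1}$, and $u'$ is $\varpi$ times a power of $z$. So the local ring at an exit is the localization of $B_\mu$ at a maximal ideal $(\varpi,g_P(z))$. This proves (2).

The image of $B_\mu$ in $L_\mu$ lies in $\mathcal O_{L_\mu}$, so it is finite over the complete ring $R$. It is therefore the product of its local rings, which are the $R_P$. ∎

Put $d_\mu(C)=\sum_{\mu_P=\mu}e_Pn_P$. A $B_\mu$-stable lattice in $L_\mu$ is a direct sum $M_\mu=\bigoplus M_P$ of lattices for the curves $C_P$. The quotient $M_\mu/\varpi M_\mu$ is a $k$-vector space of dimension $d_\mu(C)$. The operator $z$ acts on it with primary components of types $\lambda(M_P)$.

Up to powers of $z$, we have $u=\varpi^a$ and $w=\varpi^b$. Hence $n=\sum a\,d_\mu(C)$ and $m=\sum b\,d_\mu(C)$. In particular, the framed type determines $m$.

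**Lemma 5.2.** *Let $z\in GL_d(\mathbb F_q)$ have primary components of types $\lambda_P$, at distinct irreducible polynomials of degrees $e_P$. For $\eta\in S_d$, the number of complete flags $\Phi$ with $\operatorname{pos}(\Phi,z^{-1}\Phi)=\eta$ is a polynomial $G_\eta((e_P,\lambda_P)_P;q)$ in $q$. It depends only on the displayed data and is computable.*

*Proof.* This is classical. The number is the trace of $z$ composed with a standard Hecke operator, acting on functions on complete flags. So it is a sum of products of a Hecke algebra character value and a unipotent character value.

The Hecke character values are computable polynomials in $q$ [GP]. The unipotent characters are fixed integer combinations of the permutation characters on partial flags [St]. The values of these at $z$ count $z$-stable partial flags. By primary decomposition, those counts are sums of products of Hall polynomials evaluated at the $q^{e_P}$. ∎

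**Proposition 5.3.** *Let $x$ be standard, with data $(d_\mu,\eta_\mu)$, and set $d_\mu=0$ for slopes that do not occur. Then $N(x)=0$ unless $d_\mu=d_\mu(C)$ for all $\mu$. In that case*
$$N(x)=\sum_{(\lambda_P\vdash n_P)_P}\ \prod_\mu G_{\eta_\mu}\big((e_P,\lambda_P)_{\mu_P=\mu};q\big)\ \prod_PZ_{\lambda_P}(C_P;t^{e_P}). \tag{5}$$

*Proof.* Let $x_F=x$. We first show that $F$ splits along $L=\prod L_\mu$, a form of Hodge–Newton decomposition. For $y\ne0$ write $\nu_F(y)=(r(y),\mu(y),c(y))$.

Let $\nu_F(y)=(r,\mu,c)$ and $x^{-1}(\nu_F(wy))=(r',\mu',c')$. By (1), we have $r\le r'$ and $r'+\mu'\le r+\mu$. Hence
$$\mu(wy)\le\mu(y),\quad\text{and equality implies } r(wy)=r(y)+\mu(y). \tag{6}$$

Take $0\ne y\in L_{\mu_0}$. The element $z$ attached to $\mu_0$ is a unit of $\mathcal O_{L_{\mu_0}}$. So the elements $z^jy$ stay in a compact subset of $L\setminus\{0\}$, on which $r$ is bounded. Since multiplication by $u$ raises $r$ by $1$, we get
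$$r(w^jy)=j\mu_0+O(1)\qquad(j\to\pm\infty).$$
By (6), the sequence $\mu(w^jy)$ is monotone, and it takes finitely many values. The growth rate forces its eventual value in both directions to be $\mu_0$. Therefore
$$\mu(y)=\mu_0,\qquad r(wy)=r(y)+\mu_0 .$$

Nonzero elements of different $L_\mu$ thus have different values of $\nu_F$. It follows that $\nu_F(\sum y_\mu)=\min\nu_F(y_\mu)$, so $F_i=\bigoplus_\mu(F_i\cap L_\mu)$. The chain $F_i\cap L_\mu$ drops exactly at the indices with middle coordinate $\mu$. Comparing lengths over one period gives $d_\mu=d_\mu(C)$.

Fix $\mu=b/a$. For $r\in\frac1a\mathbb Z$, let $V_r$ consist of $0$ and the $y\in L_\mu$ with $r(y)\ge r$. Then $uV_r=V_{r+1}$ and $wV_r=V_{r+\mu}$. Hence $zV_r=V_r$ and $\varpi V_r=V_{r+1/a}$. So $M_\mu=V_0$ is a $B_\mu$-stable lattice, and $V_r=\varpi^{ar}M_\mu$. The chain induces complete flags $\Phi_r$ in the spaces $V_r/V_{r+1/a}$, with $\Phi_{r+1}=u\Phi_r$.

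Conversely, any such lattices $M_\mu$ and $u$-periodic flags $\Phi_r$ define a chain $F$, by taking direct sums in lexicographic order. For this chain,
$$x_F(r,\mu,c)=\big(r+\mu,\ \mu,\ \operatorname{pos}(\Phi_r,w^{-1}\Phi_{r+\mu})(c)\big).$$
So $x_F=x$ exactly when, for each $\mu$,
$$\Phi_{r+\mu}=w\Phi_r\ \ (r\notin\mathbb Z),\qquad\operatorname{pos}(\Phi_0,w^{-1}\Phi_\mu)=\eta_\mu .$$

The numbers $\mu,2\mu,\dots,(a-1)\mu$ represent the nonzero classes of $\frac1a\mathbb Z/\mathbb Z$. So the first condition determines all the flags from an arbitrary $\Phi_0$, with $w^{a-1}\Phi_\mu=\Phi_b=u^b\Phi_0$. The second condition then reads $\operatorname{pos}(\Phi_0,z^{-1}\Phi_0)=\eta_\mu$. Lemma 5.2 counts its solutions.

Finally, $F_0=\bigoplus M_P$ contains $1$ exactly when each $M_P$ does. Its degree is $\sum e_P\deg M_P$, where $\deg M_P$ is computed over $A_P$. This gives (5). ∎

## 6. Proof of Theorem 2.1

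### Large residue fields

We claim that each framed type $\mathcal T$ admits functions $Z_{\mathcal T,\lambda}\in\mathbb Q(Q,t)$ such that
$$Z_\lambda(C;t)=Z_{\mathcal T,\lambda}(q,t)\quad\text{for all $C$ of framed type $\mathcal T$ with } q\ge q_0(\mathcal T). \tag{7}$$
Induct on the least value of $c(C)$ among curves of that framed type. The case $n=1$ was done in Section 2.

Let $n\ge2$. By Proposition 4.1, there is a nonzero $D\in\mathbb Z[Q,t]$, depending only on $n$ and $m$, such that $DH$ lies in the span of the standard elements and the relations. For large $q$, the polynomial $D(q,t)$ is nonzero, so we can divide by it in $\mathbb Q((t))$.

By Proposition 3.2 and Lemma 3.1, each $Z_\lambda(C;t)$ is then a universal rational combination of standard masses. Formula (5) expresses those masses in terms of the curves $C_P$. By (4) and induction, we may substitute $Z_{\mathcal T_P,\lambda_P}(q^{e_P},t^{e_P})$, where $\mathcal T_P$ is the framed type of $C_P$. This proves (7). Every step is a finite computation.

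### All residue fields

Fix $C$ of framed type $\mathcal T$, with $q$ arbitrary. The ring $A$ is an algebra over the Witt ring $W(k)$. Let $C_r$ be the base change of $C$ along $W(k)\to W(\mathbb F_{q^r})$.

Let $h$ be a common multiple of the degrees of the infinitely near points. Suppose $r\equiv1\pmod h$. Blowing up commutes with this étale base change, and each point of the tree has exactly one point above it, of the same degree. So $C_r$ has framed type $\mathcal T$.

Fix $j$ and $\lambda$. Let $\chi(r)$ be the coefficient of $t^j$ in $Z_\lambda(C_r;t)$.

**Lemma 6.1.** *There are a monic $g\in\mathbb Z[Q]$ with no real root greater than $1$, finitely many nonzero algebraic numbers $\alpha$, and integers $m_\alpha$, such that*
$$g(q^r)\,\chi(r)=\sum_\alpha m_\alpha\alpha^r\qquad\text{for all } r\ge1 .$$

*Proof.* We may assume $l=j+\delta\ge0$. Put $V=u^{-l}R/uR$, let $d$ be its length, and let $V_r$ be its base change. The lattices counted by $\chi(r)$ correspond, under reduction modulo $uR$, to the $W(\mathbb F_{q^r})$-submodules $S\subset V_r$ such that:

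- $S$ contains $1$ and is stable under $u$ and $w$;
- $S$ has length $l+n$;
- the quotients $S/(uS+w^iS)$ have the lengths prescribed by $\lambda$.

Present $V$ as a quotient of $W(k)^d$, and lift $u,w$ to matrices. Let $p$ be the characteristic of $k$. Describe $S$ as the span of the columns of a $d\times d$ matrix over $W(\mathbb F_{q^r})/p^d$. In Witt coordinates, such matrices are the $\mathbb F_{q^r}$-points of an affine space over $k$.

Given finitely many vectors, form a matrix from them and the relations of $V$. The colength of their span in $V_r$ is the least valuation of a maximal minor, and it is at most $d$. It is therefore a constructible function of the first $d$ Witt coordinates.

All the conditions above are conditions on such colengths. So is the condition $\dim S/pS=e$. Together they define a constructible set $\mathcal X_e$ over $k$.

By Nakayama's lemma, each $S$ with $\dim S/pS=e$ comes from exactly $g_e(q^r)$ matrices, where
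$$g_e(Q)=Q^{\,d(d^2-d)+d(l+n-e)}\prod_{i=0}^{e-1}(Q^d-Q^i).$$
Thus $\chi(r)=\sum_{e\le l+n}\#\mathcal X_e(\mathbb F_{q^r})/g_e(q^r)$. Take $g=\prod_e g_e$ and apply Dwork's rationality theorem [Dw]. ∎

Let $\phi\in\mathbb Q(Q)$ be the coefficient of $t^j$ in $Z_{\mathcal T,\lambda}$. By (7), we have $\phi(q^r)=\chi(r)\in\mathbb Z$ for all large $r\equiv1\pmod h$. A rational function over $\mathbb Q$ with integer values at infinitely many integers is a polynomial. Write $g\phi=\sum_ib_iQ^i$.

For all large $r'$, we then have
$$\sum_\alpha m_\alpha\,\alpha\,(\alpha^h)^{r'}=\sum_ib_i\,q^i\,(q^{ih})^{r'} .$$
By Vandermonde's determinant, the coefficients of each exponential on the two sides agree. So the identity also holds at $r'=0$. This gives $\chi(1)=\phi(q)$, which is the required formula for $C$ itself.

It also gives
$$b_i=\sum_{\alpha^h=q^{ih}}m_\alpha\,\alpha/q^i .$$
This is a rational number and an integer combination of roots of unity, so it is an integer. Since $g$ is monic, $\phi\in\mathbb Z[Q]$. (Similar integrality arguments appear in [Ka, Ob].) Theorem 2.1 is proved. ∎

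**Example.** Take the wildly ramified order $R=\mathbb Z_2[\xi]/(\xi^2+4)$, with $u=2$ and $w=\xi$. Here $n=m=2$ and $\delta=1$. Writing $x$ as $(x(0),x(1))$, we have $\mathcal W=\{(2,3),(3,2),(1,4)\}$.

There is one exit, with ring $\mathbb Z_2[\sqrt{-1}]$. Formula (5) gives $N(2,3)=1/(1-t)$ and $N(3,2)=q/(1-t)$. Relation (R2) reads
$$(q+1)\big(N(2,3)+N(1,4)\big)=(t^{-1}+qt)\big(N(2,3)+N(3,2)\big).$$
So $Z_{(1,1)}=1/(1-t)$ and $Z_{(2)}=(t^{-1}-1+qt)/(1-t)$. By (8) below, $\zeta_R(t,1)=(1+qt^2)/(1-t)$ with $q=2$. This is the zeta function of an ordinary cusp.

## 7. Proofs of the main results

**Proof of Theorem A.** Choose any framing $u$. Since $R$ is Gorenstein, $M\mapsto I=(R:M)$ is a bijection from lattices containing $1$ to ideals of finite colength. It satisfies $\operatorname{length}(R/I)=\deg M+\delta$.

The minimal free resolution of $M$ over $A$ is given by a square matrix. Its transpose is a minimal presentation of $I\cong\operatorname{Ext}^1_A(M,A)$. So $\operatorname{gen}(I)=\operatorname{gen}(M)$, which is the number of parts $\ell(\lambda(M))$. Hence
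$$\zeta_R(t,v)=t^\delta\sum_\lambda v^{\ell(\lambda)}Z_\lambda(C;t). \tag{8}$$
By Theorem 2.1, this is given by a universal series attached to the framed type.

It remains to remove the framing. For large $r\equiv1\pmod h$, the curve $C_r$ also has a framing not tangent to $f$. That framed type depends only on the type of $f$. The universal series for the two framings agree at infinitely many values $Q=q^r$, so they are equal. ∎

**Proof of Corollary B.** Here lattices are the $\gamma$-stable $\mathcal O$-lattices, and $\lambda(M)$ is the Jordan type of $\gamma$ on $M/\pi M$. Let $\varphi_\lambda$ be the indicator function of the integral matrices whose reduction is nilpotent of type $\lambda$. Its orbital integral is the finite sum
$$O_\lambda=\sum_{[M]:\ \lambda(M)=\lambda}\frac1{\operatorname{vol}(\operatorname{Aut}M)}$$
over the $L^\times$-orbits of lattices.

Let $e_\beta$ be the residue degree of the branch $\beta$; these degrees are determined by the type. The orbit of $M$ contributes to $Z_\lambda$ the term
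$$\frac{t^{\deg M}}{\operatorname{vol}(\operatorname{Aut}M)}\int_{M\cap L^\times}t^{\sum_\beta e_\beta\operatorname{ord}_\beta y}\,d^\times y .$$
This is a Tate integral. Multiplied by $\prod_\beta(1-t^{e_\beta})$, the integral becomes a Laurent polynomial with value $\mathbf 1_M(0)=1$ at $t=1$. Therefore
$$O_\lambda=\Big(\prod_\beta(1-t^{e_\beta})\,Z_\lambda(C;t)\Big)\Big|_{t=1}.$$

The rational function $\prod_\beta(1-t^{e_\beta})Z_{\mathcal T,\lambda}$ is thus a Laurent polynomial in $t$ at infinitely many values $Q=q^r$. The degrees of these Laurent polynomials are bounded, since they come from one rational function. So its higher coefficients vanish identically, and it lies in $\mathbb Z[Q,t^{\pm1}]$. Hence $O_\lambda$ is a universal integer polynomial in $q$.

A parahoric orbital integral is a linear combination of the $O_\lambda$, whose coefficients count stable partial flags. Hall's theorem now gives (1).

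For (2), normalize the nilpotent orbital integrals as in [KT, §2]. On $GL_n(\mathcal O)$-invariant functions, they are the integrals over the nilradicals $\mathfrak n_\alpha(K)$ of standard parabolics, for $\alpha\vdash n$. The value on $\varphi_\lambda$ is the proportion of elements of $\mathfrak n_\alpha(\mathbb F_q)$ of Jordan type $\lambda$. By double counting, it equals
$$\frac{g_{\lambda\alpha}(q)\cdot\#\{\text{nilpotent matrices of type }\lambda\}}{\#\mathfrak n_\alpha(\mathbb F_q)\cdot\#\{\text{flags of type }\alpha\}} .$$
These values form a universal triangular invertible matrix, as in Lemma 3.1. Inverting it expresses the germs in terms of the $O_\lambda$.

For (3), the case $n=1$ is trivial. Otherwise start from $\mathbb F_{p'}[[u,\xi]]$, with $p'$ a large prime, and repeat the blow-ups at the bad points. On each exceptional curve, take the prescribed corners and distinct non-corner points of the prescribed degrees. Through the first good point of each branch, draw a regular germ transversal to the exceptional curve. Push these germs down.

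The resulting curve has the prescribed degrees and proximities, and the proximity equalities force its multiplicities. By Weierstrass preparation, it is defined by a squarefree distinguished polynomial of degree $n$. For $p'>n$, the companion matrix is regular semisimple and tamely ramified. ∎

**Proof of Corollary C.** A reduced plane curve germ is defined by a polynomial in suitable coordinates. Spread out this polynomial, its embedded resolution and the variety of ideals over a finitely generated subring $S\subset\mathbb C$. After localizing $S$, every specialization $S\to\mathbb F_q$ gives a curve of the same type, with all degrees equal to $1$.

By Theorem A, one polynomial $\phi\in\mathbb Z[Q]$, depending only on the type, counts the points of all these specializations. Katz's theorem [Ka] then gives $E(x,y)=\phi(xy)$. Over $\mathbb C$, the type is equivalent to the embedded topological type [Wa]. ∎

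The nested Hilbert schemes of [ORS] are stratified by Grassmann bundles over the varieties in Corollary C. So the entire algebraic side of their conjecture is a topological invariant.
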